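\documentclass[12pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}

\newcommand{\pp}{\mathbb{P}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\af}{\mathbb{A}}
\newcommand{\gm}{\mathbb{G}}
\newcommand{\mbar}{{\overline{M}}}
\newcommand{\so}{{\mathcal{O}}}
\newcommand{\cm}{{\mathcal{M}}}
\newcommand{\cn}{{\mathcal{N}}}
\newcommand{\ev}{{\operatorname{ev}}}
\newcommand{\vir}{{\operatorname{vir}}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
\title[A nonvanishing theorem]{A nonvanishing theorem in quantum
cohomology for conical extremal contractions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
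Let $X$ be a nonsingular variety with ample anticanonical class which
is equivariantly projective over an affine cone. We prove that no
nonzero rational divisor class is nilpotent in the quantum cohomology
of $X$. Ruan's problem of detecting extremal rays by Gromov--Witten
invariants is thereby solved, in every dimension, for divisorial and
small contractions with a quasi-homogeneous slice. The exceptional
locus may be singular, and its rational curves may be obstructed.
\end{abstract}

\maketitle

\setcounter{section}{-1}
\section{Introduction}

\subsection{Positivity}
Let $X$ be a nonsingular, connected, complex variety of dimension $n$
with an action of $T=\cc^*$. We call $X$ a {\em conical Fano
fibration} if:
\begin{enumerate}
\item[(i)] $X$ is projective over the affine variety
$Y=\Spec H^0(X,\so_X)$, and $-K_X$ is ample,
\item[(ii)] all points of $Y$ have the same limit $o\in Y$ under the
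action of $s\in T$ as $s\to 0$.
\end{enumerate}
If $Y$ is a point, $X$ is a Fano manifold. If $X\to Y$ is birational,
$X$ is a local model for a divisorial or flipping contraction. We will
show that the Gromov--Witten invariants of $X$ cannot all vanish
unless $X$ is an affine space. In the birational case, no complete
rational curve passes through a general point, the spaces of stable
maps are usually obstructed, and the invariants have no fixed sign.

There is, however, a positivity property in the equivariant theory.
Let $F\subset X$ be the {\em source}: the fixed component containing
the limit of a general point as $s\to 0$. Let $X^+\subset X$ be the
open set of points with limit in $F$, and let
$$p: X^+\to F$$
be the limit map. Fix a very general point $x\in X^+$, and let
$x_0=p(x)$. Let $w_1,\ldots,w_n\geq 0$ be the tangent weights at
$x_0$, and let $\nu=\sum w_i$.

Curve classes are taken in $H_2(X,\zz)$ modulo torsion. Let
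$d_\beta=\la\beta,c_1(X)\ra$, and let $\lambda$ be the equivariant
parameter of $T$. For $\beta\neq 0$, the integral
$$J_\beta(\lambda,z)=\int_{[\mbar_{0,1}(X,\beta)]^{\vir}}
\frac{\ev^*[x_0]}{z(z-\psi)},$$
evaluated by localization, is a rational function, homogeneous of
degree $-d_\beta$.

A {\em based curve of level $m\geq 1$} is a morphism $f:\af^1\to X$
satisfying
$$\lim_{t\to\infty} t^{-m}\cdot f(t)=x.$$
Let $E_m\to\pp^1$ be the $X$-bundle with transition function $t^{-m}$.
Based curves are the sections of $E_m$ which pass through $x$ over
$\infty$. The simplest is $\sigma(t)=t^m\cdot x$. The {\em class} of a
based curve $f$ is the difference $[f]-[\sigma]$, viewed as a curve
class of $X$.

\begin{theorem}\label{t:1}
Let $X$ be a conical Fano fibration.
\begin{enumerate}
\item[(i)] For all $m\geq 1$ and $\beta\neq 0$, the value
$J_\beta(m,1)$ is defined and nonnegative. If a based curve of level
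$m$ and class $\beta$ exists, then
\begin{equation}\label{e:bound}
J_\beta(m,1)\ \geq\
\frac{\prod_{i=1}^n (mw_i)!}{(a d_\beta+vm)^{m\nu+d_\beta}},
\end{equation}
where $a$ and $v$ are positive integers independent of $m$ and $\beta$.
\item[(ii)] The classes which occur for based curves of every
sufficiently large level span $H_2(X,\qq)$. If $\beta$ occurs in level
$m$, then $k\beta$ occurs in level $km$ for all $k\geq 1$.
\end{enumerate}
\end{theorem}

\subsection{Nonvanishing}
Let $H^*(X)$ denote the even cohomology with complex coefficients.
Since $X$ is projective over an affine variety, the evaluation maps
are proper. The non-equivariant 2-point invariants therefore define
operators on $H^*(X)$:
$$\Phi_\beta(\gamma)=\ev_{2*}\big(\ev_1^*(\gamma)\cap
[\mbar_{0,2}(X,\beta)]^{\vir}\big).$$
Small quantum multiplication by a divisor class $D$ is given by
$$D\star\gamma=D\cup\gamma+\sum_{\beta\neq 0}
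\la\beta,D\ra\, Q^\beta\,\Phi_\beta(\gamma).$$
The sum is finite by the ampleness of $-K_X$.

\begin{theorem}\label{t:2}
Let $X$ be a conical Fano fibration, and let $D\in H^2(X,\zz)$ be a
non-torsion class. Then $D\star$ is not nilpotent, even after the
specialization
\begin{equation}\label{e:spec}
Q^\beta=q^{d_\beta}\,y^{\la\beta,D\ra}.
\end{equation}
In particular:
\begin{enumerate}
\item[(i)] The classes $\beta$ with $\Phi_\beta\neq 0$ span
$H_2(X,\qq)$.
\item[(ii)] Unless $X\cong\af^n$, the operator $c_1(X)\star$ has a
nonzero eigenvalue at $Q=1$.
\end{enumerate}
\end{theorem}

The proof has two steps. By Theorem \ref{t:1} and the 2-point
recursion for divisors, the characteristic polynomial of the
{\em equivariant} operator $D\star$ depends upon $Q$. We then use
shift operators to show that the dependence survives at $\lambda=0$.

For Fano manifolds of pseudoindex at least 2 with the trivial action,
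both Theorems are essentially contained in the proof of the
generalized Mukai conjecture by OpenAI \cite{oai}. We take from
\cite{oai} the method of contracting the tails and counting
dimensions, the degree estimate, and the idea of comparing a lower
bound with the quantum recursion. The treatment of tails of degree 1
follows J.~Wu \cite{wu}. Both papers use complete curves through a
general point, so they do not apply to birational contractions. The
new points here are the use of twisted sections in place of such
curves, and Lemma \ref{l:rigid}.

The interpretation of $J_\beta$ as the volume of a space of based maps
goes back to \cite{gi,br}. Shift operators were introduced in
\cite{op,bmo} as lifts of Seidel's elements \cite{se}. We use the
version of H.~Iritani \cite{ir}.

\subsection{Applications}

\subsubsection{}
Let $V$ be a nonsingular projective variety, let $R$ be a
$K_V$-negative extremal ray, and let $\varphi:V\to W$ be its
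contraction. Must $R$ contain a class with a nonzero genus 0
Gromov--Witten invariant? The problem goes back to Y.~Ruan \cite{r1},
who studied surfaces and threefolds using Mori's classification
\cite{mo}. For contractions of fiber type, the answer is given by the
argument of Koll\'ar and Ruan \cite{ko,r2}.

For birational contractions in higher dimensions, nonvanishing has
been known, as far as we are aware, only when the minimal curves form
a family of the expected dimension or the invariants can be computed,
as in the toric case \cite{ri,rz}. The persistence of $K$-negative
curves in projective and K\"ahler families is known \cite{wi,llr}, but
does not by itself yield a nonzero invariant.

Let $h:W^\circ\to U$ be a morphism from an open subset of $W$ to a
nonsingular variety, possibly a point, for which $h\circ\varphi$ is
smooth. The restriction $V_u\to W_u$ of $\varphi$ to the fibers over
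$u\in U$ is a {\em slice}. We call $R$ {\em conical} if there are a
slice, a point $o'\in W_u$ with positive dimensional fiber, and a
conical Fano fibration $X\to Y$, such that $V_u\to W_u$ and $X\to Y$
become isomorphic over a common \'etale neighborhood of $o'$ and $o$.
Rays of fiber type are conical. By \cite{mo}, so are all
$K$-negative rays of threefolds.

\begin{corollary}\label{c:1}
Every conical extremal ray contains a class $\beta$ with a nonzero
2-point genus 0 Gromov--Witten invariant.
\end{corollary}

\begin{proof}
Let $Z$ be the common fiber of $V\to W$ and $X\to Y$. For either
morphism, let $\Phi_d$ be the sum of the operators $\Phi_\beta$ over
the contracted classes with $d_\beta=d$. Then $\Phi_d$ is the action
of a Borel--Moore class on the fiber square of the morphism. Hence
$\Phi_d$ acts on the cohomology of the preimage of every analytic open
subset of the base, and, in the limit, on $H^*(Z)$.

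In genus 0, the virtual class is compatible with \'etale base change
and with restriction to a fiber of a smooth morphism \cite{bf}. The
restriction maps
$$H^*(V)\longrightarrow H^*(Z)\longleftarrow H^*(X)$$
therefore commute with the operators
$$C=c_1\cup\ +\ \sum_{d>0} d\,\Phi_d.$$
The second map is an isomorphism since $T$ contracts $Y$ to $o$. By
Theorem \ref{t:2} and associativity, $C^k(1)\neq 0$ on $X$ for all
$k$. The same then holds on $V$. As $c_1(V)$ is nilpotent for the cup
product, some $\Phi_d$ is nonzero on $V$.
\end{proof}

The algebraic and symplectic invariants agree \cite{si}. So every
symplectic form on $V$ which is deformation equivalent to a K\"ahler
form is positive on every conical ray. The torus action is essential
to our proof: Ruan's problem for rays which are not conical is not
settled here.

\subsubsection{}
The Koll\'ar--Ruan argument applies when the curves of $R$ pass
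through a general point. In the presence of a torus action, the limit
of a general point suffices.

\begin{corollary}\label{c:2}
Let $\cc^*$ act on a nonsingular projective variety $V$. Let $R$ be a
$K_V$-negative extremal ray whose curves cover the source. Then $R$
contains a class with a nonzero genus 0 Gromov--Witten invariant.
\end{corollary}

\begin{proof}
The action descends to $W$. Let $W^\circ$ be an invariant affine open
set meeting the image of the source. A general point of $W^\circ$ has
its limit in $W^\circ$, so the coordinate ring of $W^\circ$ is
nonnegatively graded. The quotient $h:W^\circ\to U$ is then the limit
map onto the fixed locus. After shrinking $U$, we may assume $U$ is
nonsingular and $h\circ\varphi$ is smooth. For general $u$, the slice
$V_u\to W_u$ is a conical Fano fibration. Its vertex lies in the image
of the source, and so has a positive dimensional fiber. Corollary
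\ref{c:1} applies.
\end{proof}

For example, let a connected reductive group act on $V$ with a unique
closed orbit. For a general 1-parameter subgroup of a maximal torus,
the tangent weights along the source are nonnegative, so the source is
fixed pointwise by the opposite Borel subgroup. The source thus lies
in the closed orbit, and hence in every exceptional locus. Corollary
\ref{c:2} then covers all the $K_V$-negative rays.

\subsubsection{}
S.~Sun and J.~Zhang have proven that a complete shrinking gradient
K\"ahler--Ricci soliton is a Fano fibration over a polarized affine
cone \cite{sz}. A rational vector in the Reeb cone makes the soliton a
conical Fano fibration. By Theorem \ref{t:2}, the operator $c_1\star$
has a nonzero eigenvalue on every such soliton which is not
biholomorphic to $\cc^n$.

\section{Proofs}

\subsection{Proof of Theorem \ref{t:1}(i)}
Let $T^v$ be the vertical tangent bundle of $E_m$. If an irreducible
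family of sections dominates the fiber over $\infty$, then, for its
general member $f$, the bundle $f^*T^v$ is globally generated at
$\infty$ by generic smoothness. So $f^*T^v$ is nef. The sections for
which $f^*T^v$ is not nef form countably many families. As $x$ is very
general, $f^*T^v$ is nef for every based curve of every level.

Similarly, the complete rational curves of anticanonical degree 1 in
$X$ are not free, and so cover a closed $T$-invariant subset
$\Sigma\neq X$. We may assume $x\notin\Sigma$.

Let $d=d_\beta$. Let $\cm$ be the stack of genus 0 stable maps to
$E_m$ of class $[\sigma]+\beta$ which have no component over $\infty$
and meet the fiber over $\infty$ at $x$. Such a map consists of a
based curve together with trees lying in fibers over $\af^1$. The
bundle $f^*T^v(-\infty)$ defines a perfect obstruction theory of $\cm$
relative to the nonsingular stack of genus 0 prestable curves with a
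degree 1 map to $\pp^1$. The virtual dimension is
$$\deg f^*T^v=m\nu+d.$$

Let $\gm=\cc^*$ act on the chart $X\times\af^1$ of $E_m$ by
$$s\cdot(x',t)=(s^m\cdot x',\,st).$$
The action extends to $E_m$ and is trivial on the fiber over $\infty$.
Hence $\gm$ acts on $\cm$. Let $z$ be the equivariant parameter. We
will compute the equivariant integral of $1$ over $[\cm]^{\vir}$ in
two ways.

The only $\gm$-fixed based curve is $\sigma$, and $\sigma(0)=x_0$. Let
$$\cn=\ev^{-1}(x_0)\subset\mbar_{0,1}(X,\beta).$$
Gluing to $\sigma$ over $t=0$ embeds $\cn$ in $\cm$ as a substack
containing all the fixed points. By the exact sequence for the
restriction of $f^*T^v(-\infty)$ to $\sigma$, the virtual tangent
complexes of $\cm$ and $\cn$ differ along $\cn$ by three terms:
\begin{enumerate}
\item[(a)] The deformations $H^0(\sigma^*T^v(-\infty))$ of $\sigma$.
Here $\sigma^*T^v=\bigoplus_i\so(mw_i)$ with trivial action over
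$\infty$, so the weights are $jz$ for $1\leq j\leq mw_i$.
\item[(b)] The motion of the node along $\af^1$, of weight $z$.
\item[(c)] The smoothing of the node, of class $z-\psi$.
\end{enumerate}
Since all $w_i\geq 0$, the tangent weight at the marking of a fixed
map in $\cn$ is nonnegative. So none of the three terms has a fixed
part, and $J_\beta$ is regular at $\lambda=mz$. The virtual
localization formula \cite{gp} gives:
\begin{equation}\label{e:loc}
\int_{[\cm]^{\vir}}1=
\frac{J_\beta(mz,z)}{z^{m\nu}\prod_i (mw_i)!}.
\end{equation}

For the second computation, choose an equivariant closed embedding
$$X\subset\pp^l\times\af^{l'}$$
given by nonzero homogeneous sections $u_0,\ldots,u_l$ of $-aK_X$ and
homogeneous functions $\xi_1,\ldots,\xi_{l'}$, with $u_0(x_0)\neq 0$.
Then $u_0(x)\neq 0$ as well. Let $v_i$ and $v'_j$ be the degrees of
homogeneity of $u_i/u_0$ and $\xi_j$. These degrees are nonnegative,
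since the functions have finite limits along a general orbit. Let
$v\geq 1$ bound them all.

A based curve of class $\beta$ is described by polynomials $u_i(t)$
and $\xi_j(t)$ of degrees at most $ad+mv_i$ and $mv'_j$. We normalize
$u_0(t)$ to be monic of degree $ad$. The top coefficients are then the
coordinates of $x$. Let $\af$ be the affine space of the remaining
coefficients. The group $\gm$ acts linearly on $\af$ with weights
between $1$ and $ad+vm$.

For a map in $\cm$ with trees of anticanonical degrees
$d_1,\ldots,d_k$ over $t_1,\ldots,t_k$, we take the polynomials of the
based component and multiply each $u_i(t)$ by
$\prod_j(t-t_j)^{ad_j}$. We obtain an equivariant map
$$\mu:\cm\to\af.$$
The map $\mu$ is a morphism: it is induced by the contraction from
stable maps to tuples of polynomials (\cite{gi},
\cite[Lemma 2.6]{lly}) for the base point free system on $E_m$ spanned
by $t^ju_i$, $0\leq j\leq m(v-v_i)$. The stack of all stable maps of
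class $[\sigma]+\beta$ is proper over the space of polynomials
$\xi_j(t)$, and $\cm$ is exactly the preimage of $\af$ under the
contraction. Hence $\mu$ is proper.

The open locus $\cm^\circ\subset\cm$ of based curves is unobstructed
of dimension $m\nu+d$ and has trivial stabilizers. The map $\mu$ is
injective on $\cm^\circ$. Consider next a stratum with $k\geq 1$
trees. The based component moves in a family of dimension
$$m\nu+d-\sum_{j=1}^k d_j,$$
and $\mu$ retains only the positions and the degrees of the trees. If
$d_j=1$, the based component meets $\Sigma$ at $t_j$. As
$x\notin\Sigma$, there are only finitely many such positions on a
given based curve. The $j^{th}$ tree thus contributes at most $d_j-1$
parameters in all cases, and the image of the stratum has dimension at
most $m\nu+d-k$. We conclude:
$$\mu_*[\cm]^{\vir}=\big[\,\overline{\mu(\cm^\circ)}\,\big].$$

The right side is an effective invariant cycle, nonzero if a based
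curve of class $\beta$ exists. By passing to monomial initial ideals,
we may degenerate the cycle equivariantly to a sum of coordinate
subspaces of $\af$. The integral of $1$ over a coordinate subspace is
the reciprocal of the product of its weights. At $z=1$, the integral
\eqref{e:loc} is therefore $0$ if $\cm^\circ$ is empty, and is at
least
$$(ad+vm)^{-(m\nu+d)}$$
otherwise. Part (i) is proven.

\subsection{Proof of Theorem \ref{t:1}(ii)}
By \cite{bb}, the map $p:X^+\to F$ is a Zariski locally trivial
fibration whose fiber is a $T$-representation with positive weights.
Let $N_j$ be the weight $j$ summand of the normal bundle of $F$. The
functions of degree at most $j$ generate a subalgebra of
$p_*\so_{X^+}$ with relative spectrum $X_j$. Then $p$ factors as
$$X^+=X_{j_{\max}}\to\cdots\to X_1\to X_0=F,$$
where $X_j\to X_{j-1}$ is a torsor under the pull-back of $N_j$.

We first show that $F$ is rationally connected. Let $X'\to X$ be a
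projective birational morphism, an isomorphism over $X^+$, which
resolves the rational map $p$. Since $X$ is nonsingular and $-K_X$ is
ample over $Y$, the connected components of the fibers of $X'\to Y$
are rationally chain connected \cite[Theorem 1.2]{hm}. One of the
components over $o$ contains $F$, and so maps onto $F$. The
nonsingular projective variety $F$ is thus rationally chain connected,
hence rationally connected.

Let $\Delta_1,\ldots,\Delta_k$ be the prime divisors contained in
$X\setminus X^+$. There is an exact sequence
\begin{equation}\label{e:gysin}
\bigoplus_i\qq[\Delta_i]\to H^2(X,\qq)\to H^2(X^+,\qq)=H^2(F,\qq).
\end{equation}
The last group is spanned by divisors. So $H^2(X,\qq)$ is spanned by
the $\Delta_i$ and the closures of the pull-backs of divisors of $F$
avoiding $x_0$. Each such divisor $G$ is invariant, and defines a
divisor of $E_m$ disjoint from $\sigma$. The class $\beta$ of a based
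curve $f:\af^1\to X$ is therefore determined by
\begin{equation}\label{e:class}
\la\beta,G\ra=\deg f^*G.
\end{equation}

Let $f$ have level $m$. By \eqref{e:class}, $f(t^k)$ is a based curve
of level $km$ and class $k\beta$. Next, choose $t_0$ with
$f(t_0)\in X^+$. The map
$$t\mapsto (t-t_0)\cdot f(t)$$
extends over $t_0$ and is a based curve of level $m+1$. Its class is
again $\beta$, since each $G$ is invariant and is pulled back from $F$
on $X^+$. It remains to prove that the classes of based curves of all
levels span $H_2(X,\qq)$.

Let $g:\pp^1\to F$ satisfy $g(\infty)=x_0$. We lift $g$ successively
to sections of the bundles with fibers $X_1,X_2,\ldots$ and transition
function $t^{-m}$, passing through the image of $x$ over $\infty$. At
the $j^{th}$ step, the lifts form a torsor under
$$g^*N_j\otimes\so_{\pp^1}(mj-1).$$
The torsor is trivial for large $m$. We obtain a based curve in $X^+$,
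of class $g_*[\pp^1]$ by \eqref{e:class}. The classes of free rational
curves span $H_2(F,\qq)$ (see \cite[Lemma 2.2]{wu}), and each is
represented by a curve through the very general point $x_0$. Hence, if
$D\in H^2(X,\qq)$ vanishes on the classes of all based curves, then
$D|_F=0$. By \eqref{e:gysin}, $D$ is a combination of the $\Delta_i$.

To conclude $D=0$, we will find for each $i$ a based curve whose class
$\beta$ satisfies
\begin{equation}\label{e:delta}
\la\beta,\Delta_j\ra=\delta_{ij}\quad\text{for all } j.
\end{equation}
Let $K=\cc((t))$. Let $\mathcal{U}\subset X^+(K)$ be the set of points
which extend to arcs in $X$ meeting $\Delta_i$ with multiplicity 1 and
missing the other $\Delta_j$. The set $\mathcal{U}$ is nonempty and
$t$-adically open, and so is $p(\mathcal{U})\subset F(K)$. Rational
curves with finitely many prescribed jets exist on the rationally
connected variety $F$ \cite{ht}. We may therefore choose
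$g:\pp^1\to F$ with $g(\infty)=x_0$ and with germ at $0$ in
$p(\mathcal{U})$.

Trivialize $p$ equivariantly near $g(0)$. There are vectors of Laurent
polynomials $\eta_j$, one for each weight $j$, and an integer $c$ with
the following property: a lift of the germ of $g$ lies in
$\mathcal{U}$ if its weight $j$ coordinates equal $\eta_j$ modulo
$t^c$ for all $j$. We now lift $g$ successively as before, imposing
these congruences at $0$ and requiring regularity elsewhere. At the
$j^{th}$ step, the lifts form a torsor under
$$g^*N_j\otimes\so_{\pp^1}(mj-c-1),$$
whatever the previous choices. The torsors are trivial for large $m$.
The resulting map extends to a based curve in $X$ which leaves $X^+$
only at $t=0$. Equation \eqref{e:delta} follows from \eqref{e:class}.
Part (ii) is proven.

\subsection{Proof of Theorem \ref{t:2}}
We make the specialization \eqref{e:spec} throughout, and set
$$\deg q=\deg\lambda=\deg z=1,\qquad \deg y=0.$$
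The even equivariant cohomology $H_T^*(X)$ is free over $\cc[\lambda]$
and specializes to $H^*(X)$ at $\lambda=0$
\cite[Proposition 2.1]{ir}. Let $r$ be the rank, and fix a homogeneous
basis containing $1$.

Lift $c_1(X)$ and $D$ to equivariant classes which vanish at $x_0$.
Let $A$ and $B$ be the matrices of equivariant quantum multiplication
by these lifts, and let $A_0$ and $B_0$ be their classical parts. The
entries are homogeneous polynomials in $\lambda$ and the $Q^\beta$.
Let
$$\chi(\eta)=\det(\eta-B).$$
The first assertion of Theorem \ref{t:2} is obtained by combining
Lemmas \ref{l:moves} and \ref{l:rigid} below.

We will use the fundamental solution $M=1+O(q)$ defined by
$$(M\gamma_1,\gamma_2)=(\gamma_1,\gamma_2)+\sum_{\beta\neq 0}Q^\beta
\int_{[\mbar_{0,2}(X,\beta)]^{\vir}}
\frac{\ev_1^*(\gamma_1)\,\ev_2^*(\gamma_2)}{z-\psi_2}.$$
Its coefficients are rational in $\lambda$ and $z$. By
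\cite[Proposition 2.2]{ir} and the divisor equation,
\begin{equation}\label{e:qde}
zq\partial_qM+A_0M=MA,\qquad zy\partial_yM+B_0M=MB.
\end{equation}
Coefficient by coefficient, these equations are the equivariant form
of the relation between $\ev_1^*(D)$ and $\ev_2^*(D)$ in
\cite[Corollary 1]{lp}.

\begin{lemma}\label{l:moves}
The polynomial $\chi$ is not independent of $Q$.
\end{lemma}

\begin{proof}
Set $\lambda=1$, and suppose $\chi$ has constant coefficients. Let
$$s=\sum_{d,e}s_{d,e}\,q^dy^e$$
be the row vector representing $\gamma\mapsto (M\gamma)|_{x_0}$. Since
the lifts vanish at $x_0$, equations \eqref{e:qde} become:
\begin{equation}\label{e:rec}
zq\partial_q s=sA,\qquad zy\partial_y s=sB.
\end{equation}
We will estimate $s_{d,e}$ at $z=1/m$ in the range $d\leq m/2$. All
constants $C_i$ below are independent of $m$.

The eigenvalues of $A_0$ are the weights of the lift of $c_1(X)$ on
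the fixed components, and so are integers. Hence
$$\big\|(d/m-A_0)^{-1}\big\|\leq C_1(m/d)^r
\qquad\text{for } 1\leq d\leq m/2.$$
The first equation of \eqref{e:rec} expresses $s_{d,e}(dz-A_0)$ as a
fixed finite combination of coefficients with smaller $d$. By
induction, $s_{d,e}$ is regular at $z=1/m$, and
\begin{equation}\label{e:upper}
\|s_{d,e}\|\ \leq\ C_2^{\,d+1}\Big(\frac{m^d}{d!}\Big)^r
\ \leq\ C_3^{\,m}\qquad\text{for } d\leq m/2.
\end{equation}

By Theorem \ref{t:1}(ii), there is a class $\beta$ with
$e_0=\la\beta,D\ra\neq 0$ which occurs in every large level. Choose
such a level $m_0\geq 2d_\beta$ for which $\theta=e_0/m_0$ is not a
root of $\chi$. Let
$$(m,d,e)=k\,(m_0,d_\beta,e_0),\qquad k\geq 1.$$
By the string equation and homogeneity, the value of $s_{d,e}$ on the
class $1$ is
$$m^d\sum_{\beta'}J_{\beta'}(m,1),$$
where the sum is over the classes with $Q^{\beta'}=q^dy^e$. Every term
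is nonnegative, and \eqref{e:bound} applies to the term $k\beta$.
Using $(mw_i)!\geq (m/3)^{mw_i}$ and $d\leq m$, we find:
\begin{equation}\label{e:lower}
\|s_{d,e}\|\ \geq\ C_4^{-m}.
\end{equation}

On the other hand, the second equation of \eqref{e:rec} implies, by
induction on $j$,
$$(zy\partial_y)^js=s\,(B^j+zR_j)$$
for matrices $R_j$ with entries in $\cc[z,q,y^{\pm1}]$. As
$\chi(B)=0$, we obtain
$$\chi(zy\partial_y)\,s=z\,sR$$
for a matrix $R$ of the same kind. Let $L\geq 1$ bound the absolute
values of the exponents of $y$ in $R$. Choose $\epsilon>0$ such that
$\chi$ has no root in $[\theta-\epsilon,\theta+\epsilon]$. Whenever
$d'\leq m/2$ and $|e'-\theta m|\leq\epsilon m$, comparison of
coefficients gives:
$$\|s_{d',e'}\|\ \leq\ \frac{C_5}{m}\,
\max\big\{\,\|s_{d'',e''}\|\ :\ d''\leq d',\ |e''-e'|\leq L\,\big\}.$$
Starting from $(d,e)$, we may apply the inequality
$\lfloor\epsilon m/L\rfloor$ times. By \eqref{e:upper},
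$$\|s_{d,e}\|\ \leq\ (C_5/m)^{\lfloor\epsilon m/L\rfloor}\,C_3^{\,m}.$$
For large $k$, the bound contradicts \eqref{e:lower}.
\end{proof}

\begin{lemma}\label{l:rigid}
If $B$ is nilpotent at $\lambda=0$, then $\chi$ is independent of $Q$.
\end{lemma}

\begin{proof}
The identity cocharacter of $T$ is semi-negative in the sense of
\cite{ir}. The associated shift operator has the form
$S\,e^{-z\partial_\lambda}$ for a matrix $S$ with the following
properties \cite[\S 3]{ir}:
\begin{enumerate}
\item[(a)] $S$ is defined without localization. The entries are
homogeneous, and so are polynomials in $\lambda$, $z$, and the
$Q^\beta$.
\item[(b)] The shift operator commutes with the quantum connection.
Since $D$ has weight 0 on the source, the commutation reads
$$zy\partial_yS+B(\lambda)\,S=S\,B(\lambda-z).$$
\item[(c)] Let $P(\lambda)$ be the matrix of restriction to the fixed
locus. Then
$$P(\lambda)\,M(\lambda)\,S=\Theta\,P(\lambda-z)\,M(\lambda-z).$$
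On each fixed component, $\Theta$ is multiplication by a monomial in
$Q$ times a ratio of products of factors $\rho+w\lambda+jz$, where
$w\neq 0$ is a normal weight and $\rho$ is a Chern root.
\end{enumerate}

Write $S=S_0+zS_1+\cdots$. We first check that $\det S_0\neq 0$. By
\eqref{e:qde},
$$zq\partial_q\log\det M=\tr(A-A_0).$$
The right side is a polynomial of degree 1 divisible by $q$, and so
does not involve $\lambda$. Hence $\det M$ does not involve $\lambda$.
By (c),
$$\det S=\det\Theta\cdot\frac{\det P(\lambda-z)}{\det P(\lambda)},$$
which is nonzero at $z=0$.

Let $\partial=y\partial_y$. The terms of order 0 and 1 in $z$ of (b)
yield:
\begin{equation}\label{e:first}
[B,S_0]=0,\qquad
\partial_\lambda B=-S_0^{-1}\partial S_0-[B,\,S_0^{-1}S_1].
\end{equation}
We work over the algebraically closed field of Puiseux series in
$\lambda$ with coefficients in $\overline{\cc(q,y)}$. The derivation
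$\partial$ acts on the coefficients. Let $b$ be an eigenvalue of $B$
of multiplicity $k$. The generalized eigenspaces of $B$ are preserved
by $S_0$. Let $\delta\neq 0$ be the determinant of $S_0$ on the
generalized eigenspace of $b$.

Pass to a basis adapted to the generalized eigenspaces. The change of
basis alters $\partial_\lambda B$ and $\partial S_0$ by commutators
with the block diagonal matrices $B$ and $S_0$ respectively. These
corrections do not affect the trace of the diagonal block of $b$ in
the second equation of \eqref{e:first}. Taking the trace, we find:
\begin{equation}\label{e:lag}
k\,\partial_\lambda b=-\frac{\partial\delta}{\delta}.
\end{equation}
Equation \eqref{e:lag} is a form of the Lagrangian property of the
joint spectrum of divisors and Seidel elements (compare \cite{te}).

Let $\ord$ denote the order in $\lambda$. Since $\partial$ acts on
coefficients, the right side of \eqref{e:lag} has order at least 0. By
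the nilpotence hypothesis, $\ord b>0$. So, if $b\neq 0$,
$$\ord b=1+\ord\partial_\lambda b\geq 1.$$
The $j^{th}$ elementary symmetric function of the eigenvalues of $B$
is therefore divisible by $\lambda^j$. It is also a homogeneous
polynomial of degree $j$ in $\lambda$ and the $Q^\beta$. As every
nonzero effective class has $d_\beta>0$, the polynomial is a constant
multiple of $\lambda^j$.
\end{proof}

By the two Lemmas, $D\star$ is not nilpotent. If $D$ vanished on all
$\beta$ with $\Phi_\beta\neq 0$, then $D\star$ would be the nilpotent
operator $D\cup$. Statement (i) follows.

Suppose the fiber of $X\to Y$ over $o$ is finite. The locus in $Y$ of
positive dimensional fibers is closed and invariant, and so is empty.
Then $X=Y$ is a nonsingular cone, hence an affine space. Otherwise $X$
contains a complete curve, and $c_1(X)$ is not torsion. The
coefficients of the characteristic polynomial of $c_1(X)\star$ are
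monomials in $qy$ by homogeneity. Statement (ii) follows by setting
$q=y=1$.

\section{Examples}

\subsection{Line bundles over projective space}
Let $X$ be the total space of $\so_{\pp^l}(-k)$ for $1\leq k\leq l$,
with $T$ scaling the fibers. The source is the zero section. For
$k\geq 2$, every rational curve in $X$ is obstructed.

A based curve of level $m$ and degree $j$ over $\pp^l$ is given by
$l+1$ polynomials of degree $j$ without common zero and one polynomial
of degree $m-kj$, all with prescribed leading coefficients. For
$m\geq kj$, equation \eqref{e:loc} yields
$$J_j(m,1)=\frac{m!}{(m-kj)!\,(j!)^{l+1}},$$
in agreement with the hypergeometric formula
$$J_j(\lambda,z)=
\frac{\prod_{i=0}^{kj-1}(\lambda-iz)}{(j!\,z^j)^{l+1}}.$$
For $j>0$, these functions all vanish at $\lambda=0$. Theorem
\ref{t:2} therefore cannot be deduced from Theorem \ref{t:1} by
specializing $J$.

The hyperplane class $H$ satisfies the quantum relation
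$$H^{l+1}=Q\,(\lambda-kH)^k,$$
and $S_0$ is quantum multiplication by $\lambda-kH$. Equation
\eqref{e:lag} may be checked by differentiating the relation. At
$\lambda=0$, the nonzero eigenvalues predicted by Theorem \ref{t:2}
are the roots of
$$b^{\,l+1-k}=(-k)^k\,Q.$$

\subsection{Vector bundles and quotients}
Let $Z$ be any nonsingular projective variety of positive dimension.
Let $N$ be a vector bundle on $Z$ for which $N^\vee$ and
$c_1(Z)+c_1(N)$ are ample. The total space of $N$ is a conical Fano
fibration, and the contraction of the zero section is small if the
rank is at least 2. Theorem \ref{t:2} applies without any knowledge of
the spaces of rational curves in $Z$.

Further examples are obtained from a representation $E$ of a connected
reductive group. If the group acts freely on the semistable locus for
the character $\det E$, the quotient is a conical Fano fibration for
the scaling action. Moduli spaces of quiver representations with
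canonical stability and no strictly semistable points are included,
and the quiver may have oriented cycles.

The ampleness of $-K_X$ cannot be weakened to nefness. The cotangent
bundle of $\pp^1$ satisfies all the other hypotheses, and its
equivariant quantum product is deformed. Since it deforms to an affine
quadric, its non-equivariant product is classical.

\end{document}
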